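\documentclass[11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmlet}{Theorem}
\renewcommand{\thethmlet}{\Alph{thmlet}}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\va}{{\vec a}}
\newcommand{\vm}{{\vec m}}
\newcommand{\one}{{\vec 1}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\wT}{\widetilde{\mathbf{T}}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
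\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\hooks}{\overset{s}{\hookrightarrow}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Unconditional ellipsoidal superpotentials and ellipsoids in balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
McDuff and Siegel showed that counts of rational curves with a multidirectional tangency constraint obstruct stabilized ellipsoid embeddings, under semipositivity and two numerical hypotheses. We extend these counts, and the obstruction, to every closed symplectic manifold and every constraint. The extended counts are universal polynomials in descendant Gromov--Witten invariants. We deduce the Mikhalkin--Siegel recursion for the ellipsoidal superpotential without using symplectic field theory. We then show, in every dimension, that the obstruction is complete for embeddings of $E(a_1,\dots,a_n)$ into balls of capacity less than $(n+1)/\sum a_s^{-1}$. In this range stabilization never helps, and the maximal ellipsoids are the ball itself, a Fibonacci family and a Pell family.
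\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}

Let $E(\va)=\{\pi\sum_s|z_s|^2/a_s\le 1\}\subset\C^n$, and let $\MM_k=\MM^\va_k$ be the $k$th smallest element of the multiset $\{ja_s\mid j\ge1,\ 1\le s\le n\}$. Given a closed symplectic manifold $(M^{2n},\omega)$ and $A\in H_2(M)$, McDuff and Siegel \cite{MS1} count rigid planes in class $A$ with a negative end on a small copy of $\partial E(\va)$. They call this count the ellipsoidal superpotential, and they identify it with a count of spheres having prescribed contact orders $\vm=(m_1,\dots,m_n)$ with the coordinate hyperplanes at a point. Their main theorem \cite[Thm.~A]{MS1} states that the count is an invariant, and that if it is nonzero then
\[
E(\va)\times\C^N\hooks M\times\C^N\quad\Longrightarrow\quad \MM_{c_1(A)-1}\le\omega(A).
\]
That theorem has three hypotheses. Both $M$ and $M\times\C^N$ must be semipositive. The class $A$ and the Reeb orbit must have no common divisibility. Finally, $\va$ must be rationally independent and satisfy Assumption~($*$), which implies
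\begin{equation}\label{eq:star}
\MM_{b_1-1}+\dots+\MM_{b_k-1}<\MM_{c_1(A)-1}\quad\text{whenever } k\ge2,\ b_i\ge2,\ \textstyle\sum b_i\le c_1(A).
\end{equation}
This last condition is restrictive. It holds for suitable $\va$ when $\vm=(p,q,1,\dots,1)$ with $p,q$ coprime, but it excludes many constraints which matter for ellipsoids of dimension six or more (see Remark~\ref{rmk:outside}).

This paper has two goals:
\begin{itemize}
\item to define the counts and prove the obstruction with none of these hypotheses;
\item to show that the resulting obstruction is sharp for the ball, in all dimensions, throughout an explicit range.
\end{itemize}

\subsection{Multidirectional tangency constraints}

For $v\in\Z^n_{\ge0}$ put $|v|=\sum v_s$ and $v!=\prod v_s!$. Let
\[
G_A=G_{M,A}=\langle\psi^{c_1(A)-2}\,\mathrm{pt}\rangle_{A}\in\Q
\]
be the genus zero one-point descendant invariant of $M$, with $G_A=0$ if $c_1(A)<2$.

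Let $J$ be a tame almost complex structure which is integrable near $x_0\in M$, and let $z_1,\dots,z_n$ be holomorphic coordinates centered at $x_0$. Consider a genus zero stable map $u$ with one marked point, which is sent to $x_0$. Delete the maximal tree of constant components containing the marked point, if there is one. We call the remaining connected pieces the {\bf leaves} of $u$. Each leaf has a {\bf base point}, which is the node where it was attached, or the marked point if nothing was deleted. Let $m^i_s\in\Z_{\ge1}\cup\{\infty\}$ be the order of $z_s\circ u$ at the base point of the $i$th leaf. We say that $u$ is {\bf $\vm$-admissible} if
\begin{equation}\label{eq:adm}
\sum_i\min_s a_sm^i_s\ \ge\ \min_s a_sm_s\qquad\text{for all }\va\in\R^n_{>0}.
\end{equation}
These are the hidden constraints of \cite[Prop.~C]{MS1}. For a map with one leaf they say that the contact orders are at least $\vm$.

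\begin{thmlet}\label{thm:A}
For each $\vm\in\Z^n_{\ge1}$ there are rational numbers $\kappa^\vm(b_1,\dots,b_k)$ with the following property. Let $M^{2n}$ be any closed symplectic manifold, let $A$ be any class with $c_1(A)=|\vm|-n+2$, and put
\begin{equation}\label{eq:N}
\bN^\vm_{M,A}:=(\vm-\one)!\,G_A+\sum_{k\ge2}\ \sum_{B_1+\dots+B_k=A}\kappa^\vm\big(c_1(B_1),\dots,c_1(B_k)\big)\,G_{B_1}\cdots G_{B_k}.
\end{equation}
\begin{enumerate}[label=(\alph*)]
\item Suppose that, for some $J$ and coordinates as above, every $\vm$-admissible map in class $A$ is a simple sphere which is regular for the constrained problem. Then there are finitely many, and their signed count is $\bN^\vm_{M,A}$. This applies to generic $J$ under the hypotheses of \cite[Thms.~A and B]{MS1}, so $\bN^\vm_{M,A}$ extends the counts defined there.
\item If $\bN^\vm_{M,A}\ne0$, then for every $\va\in\R^n_{>0}$ and every $N\ge0$, the existence of a symplectic embedding $E(\va)\times\C^N\hooks M\times\C^N$ implies $\min_s a_sm_s\le\omega(A)$.
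\end{enumerate}
\end{thmlet}

The sum in \eqref{eq:N} is finite by Gromov compactness. The formula shows that $\bN^\vm_{M,A}$ is invariant under symplectic deformation.

\subsection{Ellipsoidal superpotentials}

Fix $\va\in\R^n_{>0}$, and list the numbers $ja_s$ in increasing order, breaking ties in any fixed way. Let $\Gamma_k\in\Z^n_{\ge0}$ record how many of the first $k$ terms come from each index $s$. Thus
\begin{equation}\label{eq:Gamma}
|\Gamma_k|=k,\qquad \max_s a_s\Gamma_{k,s}=\MM_k=\min_s a_s(\Gamma_{k-1,s}+1).
\end{equation}
Define rational numbers $\wT_A$, vanishing when $c_1(A)<2$, by the recursion
\begin{equation}\label{eq:rec}
G_A=\sum_{k\ge1}\frac1{k!}\sum_{B_1+\dots+B_k=A}\frac{\wT_{B_1}\cdots\wT_{B_k}}{(\Gamma_{c_1(B_1)-1}+\dots+\Gamma_{c_1(B_k)-1})!},
\end{equation}
and put $\bT^\va_{M,A}:=\wT_A\cdot\Gamma_{c_1(A)-2}!/\Gamma_{c_1(A)-1}!$.

The recursion \eqref{eq:rec} is due to Mikhalkin and Siegel \cite{MiS}. They derive it, and state the corresponding embedding obstruction, within symplectic field theory. As noted in \cite[\S1]{MS3}, such derivations use structural properties of that theory which have not been fully established. We take \eqref{eq:rec} as a definition and prove the following.

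\begin{thmlet}\label{thm:B}
Let $M^{2n}$ be any closed symplectic manifold and let $\va\in\R^n_{>0}$.
\begin{enumerate}[label=(\alph*)]
\item Under the hypotheses of \cite[Thm.~A]{MS1}, $\bT^\va_{M,A}$ is the signed count of planes defined there.
\item If $E(\va)\times\C^N\hooks M\times\C^N$ for some $N\ge0$, then
\begin{equation}\label{eq:U}
\MM_{c_1(A)-1}\le\omega(A)\qquad\text{for every $A$ with }\bT^\va_{M,A}\ne0.
\end{equation}
\item Condition \eqref{eq:U} holds if and only if $\min_s a_sm_s\le\omega(A)$ for every pair $(\vm,A)$ with $\bN^\vm_{M,A}\ne0$.
\end{enumerate}
\end{thmlet}

\subsection{Sharpness for the ball}

Write $B^{2n}(\mu)=E(\mu,\dots,\mu)$, and let $\CP^n(\mu)$ have lines of area $\mu$. Define two increasing sequences by
\[
\beta_0=2,\quad \beta_{j+1}=3-\frac1{\beta_j},\qquad\qquad \beta'_0=1,\quad\beta'_{j+1}=2-\frac1{2\beta'_j}.
\]
The first is $2,\frac52,\frac{13}5,\frac{34}{13},\dots$ and consists of ratios of Fibonacci numbers. The second is $1,\frac32,\frac53,\frac{17}{10},\dots$ and is built from Pell numbers.

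\begin{thmlet}\label{thm:C}
Let $n\ge2$, let $\va\in\R^n_{>0}$, and suppose that
\[
0<\mu<\frac{n+1}{a_1^{-1}+\dots+a_n^{-1}}.
\]
Then the following are equivalent.
\begin{enumerate}[label=(\alph*)]
\item For all $\lambda<1$ we have $E(\lambda\va)\hooks B^{2n}(\mu)$.
\item For some $N\ge0$ and all $\lambda<1$ we have $E(\lambda\va)\times\C^N\hooks\CP^n(\mu)\times\C^N$.
\item The superpotential inequalities \eqref{eq:U} hold for $M=\CP^n(\mu)$.
\item After a permutation of the coordinates, $E(\va/\mu)$ is contained in one of
\[
B^{2n}(1),\qquad E\big(\beta_j,\tfrac1{\beta_j},1,\dots,1\big),\qquad E\big(2\beta'_j,\tfrac1{\beta'_j},\tfrac12,1,\dots,1\big)\qquad(j\ge0),
\]
where the last family occurs only for $n\ge3$.
\end{enumerate}
\end{thmlet}

Each ellipsoid in (d) satisfies the hypothesis with $\mu=1$ and has the volume of $B^{2n}(1)$. For example, the last family gives full fillings of $B^6(6)$ by $E(3,4,18)$ and of $B^6(30)$ by $E(15,18,100)$. These embeddings follow from known results \cite{McSch,FM,BH}. The new content is that there are no others in this range, even after stabilizing.

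For $n=2$, Theorem~\ref{thm:C} is the lower bound in the solution of the stabilized problem for the four-ball \cite{CGH,MS3}. For $n\ge3$, the closest earlier result that we know is due to Faisal \cite{Fai}. He proves the bound $\mu\ge(n+1)/\sum a_s^{-1}$ for stabilized embeddings into $B^{2n}(\mu)$ when all but one of the axes are sufficiently long. Siegel \cite{Sie} remarks that for $n\geq 3$ no formula had been conjectured for the unstabilized problem.

\begin{rmk}\label{rmk:outside}
Theorem~\ref{thm:C} involves constraints outside the scope of \cite{MS1}. One is $\vm=(2,13,6)$ for curves of degree $5$ in $\CP^3$. It violates \eqref{eq:star} for every $\va$ which gives rise to it, because it can split formally into two copies of $(1,7,3)$.
\end{rmk}

\begin{rmk}
We do not prove that the superpotential is a complete obstruction in general. For $n\ge3$ and $N\ge1$, we do not know whether (b) and (c) of Theorem~\ref{thm:C} remain equivalent for larger $\mu$. Also, the counts in Theorems~\ref{thm:A} and~\ref{thm:B} are in general virtual and rational. We do not claim that they count simple curves outside the situation of Theorem~\ref{thm:A}(a).
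\end{rmk}

\section{Cusp classes}\label{sec:cusp}

The main result of this section is Proposition~\ref{prop:cusp}. It writes the class of the locus of curves with contact orders $\vm$ in a form that can be integrated using only the splitting axiom. We state it in \S\ref{ss:weighted}, set up a local model in \S\ref{ss:local}, and give the proof in \S\ref{ss:proofcusp}. Imposing one order of contact at a time and recording the boundary terms is an idea of Gathmann \cite{Gat}.

Cohomology has rational coefficients throughout. Fix $\vm$ and put $K=\max_sm_s$.

\subsection{Weighted curves}\label{ss:weighted}

A {\bf weighted curve} is a connected genus zero nodal curve $C$ with a smooth marked point $o$ and a nonnegative integer weight on each component. Components of weight zero must have at least three special points. Weighted curves of total weight $d\ge1$ form a smooth stack $\fM_d$. It is the quotient by $\mathrm{PGL}_{d+1}$ of the smooth variety of linearly nondegenerate one-pointed stable maps of degree $d$ to $\CP^d$ (compare \cite{AMS}). Let $\psi$ be the first Chern class of the cotangent line at $o$.

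The {\bf ghost tree} of $C$ is the maximal connected union of weight zero components containing $o$, and may be empty. Leaves and base points are defined as in the introduction. The {\bf root} of a leaf is the component containing its base point. It has positive weight.

For $k\ge2$ there are gluing maps
\[
\iota:\Mb_{0,k+1}\times\fM_{d_1}\times\dots\times\fM_{d_k}\longrightarrow\fM_{d_1+\dots+d_k}
\]
of codimension $k$, in which the first factor has weight zero. For $k=1$ we let $\Mb_{0,2}$ be a point and $\iota$ the identity. Write $\psi_i$ for the class $\psi$ on $\fM_{d_i}$.

Let $\lambda_1,\dots,\lambda_n$ be the equivariant parameters of $T=(\C^*)^n$. A {\bf ghost class} is a sequence $\beta_d\in H^*(\fM_d)[\lambda]$ of the form
\[
\beta_d=\sum_{k\ge1}\ \sum_{d_1+\dots+d_k=d}\iota_*\theta_k,\qquad \theta_k\in H^*(\Mb_{0,k+1})[\psi_1,\dots,\psi_k,\lambda],
\]
where the $\theta_k$ are independent of the weights and almost all zero. Ghost classes are preserved by multiplication by $\psi$ and by $\lambda_s$. They are also preserved by gluing: if $\gamma\in H^*(\Mb_{0,k+1})$ and $\beta^1,\dots,\beta^k$ are ghost classes, then so is $\sum\iota_*(\gamma\times\beta^1_{d_1}\times\dots\times\beta^k_{d_k})$.

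On each weighted curve let $\cL$ be the line bundle, trivialized at $o$, whose degree on each component is $K$ times the weight. Let $\cE_d$ be the stack of tuples $(C,Q,f)$, where
\[
Q\in H^0(\cL),\quad Q(o)=1,\qquad f=(f_1,\dots,f_n)\in H^0(\cL)^n,\quad f(o)=0.
\]
Since $H^1(\cL(-o))=0$, this is an affine bundle over $\fM_d$. The torus $T$ scales the $f_s$, and $H^*_T(\cE_d)=H^*(\fM_d)[\lambda]$. The map $h=f/Q$ is holomorphic near the ghost tree and the base points, and vanishes on them. It therefore has contact orders $m^i_s$ on each leaf, and \eqref{eq:adm} makes sense for points of $\cE_d$. Our sign convention is that the $j$th Taylor coefficient of $h_s$ at $o$, where the lower ones vanish, is a section of an equivariant line bundle with first Chern class $\lambda_s+j\psi$.

Let $\cZ_d\subset\cE_d$ be the closure of the locus where the ghost tree is empty and each $h_s$ vanishes to order at least $m_s$ at $o$. It has codimension $|\vm|-n$.

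\begin{prop}\label{prop:cusp}
The equivariant fundamental classes $\Theta_d=[\cZ_d]$ form a ghost class, with
\[
\theta_1=\prod_{s=1}^n\prod_{j=1}^{m_s-1}(\lambda_s+j\psi).
\]
\end{prop}

\subsection{A local model}\label{ss:local}

Let $\cJ$ be the vector space of $K$-jets of maps $(\C,0)\to(\C^n,0)$, viewed as polynomials. The connected solvable group $\cG=\{y\mapsto\alpha y/(1+\beta y)\}$ acts linearly on $\cJ$. The jet of $h$ at the base point of a leaf is an element of $\cJ$ modulo $\cG$.

Let $C_0$ be a weighted curve with $l$ leaves. Choose a nonspecial point $p_i$ on the $i$th root, and a rational function $y_i$ on $C_0$ with $y_i(o)=0$ whose only pole is a simple pole at $p_i$. The function $y_i$ is constant on all other components. These choices extend to nearby curves $C$. For small $\eps$ put
\[
C^\circ=\{|y_i|\le\eps\text{ for all }i\}\subset C.
\]
Given a holomorphic map $h:C^\circ\to\C^n$ with $h(o)=0$, define $g_1,\dots,g_l\in\cJ$ by
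\[
g_i(y)=\sum_{j=1}^Kc_{ij}y^j,\qquad c_{ij}=\frac1{2\pi\sqrt{-1}}\oint_{|y_i|=\eps}h\,y_i^{-j-1}\,dy_i.
\]

\begin{lemma}\label{lem:trunc}
The maps $h$ and $\sum_ig_i(y_i)$ have the same $K$-jet at the base point of every leaf of $C$.
\end{lemma}

\begin{proof}
Let $R$ be a root of $C$. If $p_i\notin R$ then $y_i|_R=0$. If $p_i\in R$ then $y_i|_R$ has degree one and vanishes at the base point. The set $R\cap C^\circ$ is a sphere with disjoint discs removed, one around each $p_i\in R$. By Cauchy's formula, $h=\sum_{p_i\in R}\sum_{j\ge1}c_{ij}y_i^j$ on this set. The terms with $j>K$ do not affect the $K$-jet.
\end{proof}

Let $\mathcal B_l$ be the space of one-pointed genus zero stable maps $(y_1,\dots,y_l)$ to $(\CP^1)^l$ of degree $(1,\dots,1)$ sending the marked point to $0$. It is a smooth projective variety. Put $\cP_l=\mathcal B_l\times\cJ^l$. A point of $\cP_l$ has a ghost tree and leaves, and it has leaf jets given by $\sum_i g_i(y_i)$. The locus with $l$ leaves is $\Mb_{0,l+1}\times\cJ^l$.

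\begin{lemma}\label{lem:model}
Near a point of $\cE_d$ with $l$ leaves, choose the $y_i$ as above and regard them as additional data. On the resulting smooth chart, $\rho(C,Q,f,y)=(y,g)$ defines a holomorphic submersion to $\cP_l$ which preserves ghost trees, leaf jets and the cotangent line at $o$.
\end{lemma}

\begin{proof}
We take $\eps$ so small that $Q$ has no zero on $C^\circ$. Stabilizing the map $y$ contracts only subtrees attached outside $C^\circ$. So the ghost tree and the cotangent line are unchanged, and the jets are preserved by Lemma~\ref{lem:trunc}. The map to $\mathcal B_l$ is a submersion, because the contracted subtrees can be reattached to any nearby stable map. At the central point, $g_i$ is the jet of $h$ on the $i$th leaf. These jets depend linearly on $f$. They can be prescribed arbitrarily, since $\cL$ has degree at least $K$ on each root and nonnegative degree elsewhere.
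\end{proof}

The next lemma is the analogue for $\cE_d$ of \cite[Prop.~C]{MS1}.

\begin{lemma}\label{lem:hidden}
Every point of $\cZ_d$ is $\vm$-admissible.
\end{lemma}

\begin{proof}
Fix $\va$ and put $\tau=\min_s a_sm_s$. We may assume that $h$ is not identically zero on any root. The given point is a limit of smooth curves with maps $h_\nu$ of contact orders at least $\vm$. The function $\varphi_\nu=\max_sa_s\log|h_{\nu,s}|$ is subharmonic on $C_\nu^\circ$ and has Lelong number at least $\tau$ at $o$. Let $\bar\varphi_{\nu,i}(r)$ be its mean over the circle $|y_i|=e^r$. Fix $r\ll0$. For large $\nu$, Green's formula gives
\[
\sum_i\big(\bar\varphi_{\nu,i}(r)-\bar\varphi_{\nu,i}(r-1)\big)\ge\tau.
\]
Let $\nu\to\infty$ and then $r\to-\infty$. The $i$th term tends to $\min_sa_sm^i_s$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:cusp}}\label{ss:proofcusp}

We prove a more general statement. Let $Y$ be a connected smooth projective variety, and let $V\subset Y\times\cJ^k$ be an irreducible subvariety invariant under $\cG^k\times T$. On the open part of $Y\times\cE_{d_1}\times\dots\times\cE_{d_k}$ where all ghost trees are empty, taking jets is a smooth map to $Y\times[\cJ/\cG]^k$. Let $\overline V$ be the closure of the preimage of $V$. We extend this notation linearly to cycles.

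Call a family of classes on the spaces $Y\times\prod\cE_{d_i}$ {\bf universal} if it is a $\Q[\lambda]$-linear combination, independent of the $d_i$, of products $\gamma\times\beta^1_{d_1}\times\dots\times\beta^k_{d_k}$, where $\gamma\in H^*(Y)$ and the $\beta^i$ are ghost classes. We show that $[\overline V]$ is universal for all $Y$ and $k$, by induction on the codimension $r$ of $V$. The case $r=0$ is clear.

\medskip\noindent\emph{Step 1: divisors of eigenfunctions.} Let $V_1$ be invariant and irreducible of codimension $r-1$, and let $\phi\neq 0$ be a rational function on $V_1$ which is an eigenfunction of $\cG^k\times T$. We claim that $[\overline{\dv\phi}]$ is universal.

The function $\phi$ defines a rational section of an equivariant line bundle on $\overline V_1$. Its first Chern class $\chi$ is a fixed integer combination of the $\psi_i$ and $\lambda_s$. Hence
\begin{equation}\label{eq:div}
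\chi\cdot[\overline V_1]=[\overline{\dv\phi}]+\sum_{\vec l\ne\one}[D_{\vec l}\,].
\end{equation}
Here $D_{\vec l}$ is the part of the divisor at whose generic points the $i$th curve has $l_i$ leaves. The left side is universal by induction.

Make the same construction with each $\cE_{d_i}$ replaced by $\cP_{l_i}$. Let $D'_{\vec l}$ be the part of the resulting divisor which lies in the deepest stratum
\[
Y'\times\cJ^{|\vec l|},\qquad Y'=Y\times\prod_i\Mb_{0,l_i+1}.
\]
This cycle does not depend on the $d_i$. Closures and divisors commute with pullback by a submersion. So Lemma~\ref{lem:model} shows that, near any point with $\vec l$ leaves, $D_{\vec l}$ is the pullback of $D'_{\vec l}$ under the map recording the ghost trees and the leaf jets.

This holds for every ordering of the leaves and every choice of coordinates on the roots. Therefore $D'_{\vec l}$ is invariant under the connected group $\cG^{|\vec l|}\times T$, and so is each of its components. Moreover
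\[
D_{\vec l}=\frac1{\vec l\,!}\sum\iota_*\overline{D'_{\vec l}}\,,
\]
where the sum is over all distributions of the weights among the leaves. The codimension of $D'_{\vec l}$ is $r-\sum_{l_i\ge2}l_i<r$, so only finitely many $\vec l$ occur. By induction, the K\"unneth formula for $Y'$, and the gluing property of ghost classes, $[D_{\vec l}\,]$ is universal. This proves the claim.

\medskip\noindent\emph{Step 2: general $V$.} We use a standard argument for solvable groups (compare \cite{FMSS}). Choose a complete flag $0=H_0\subset H_1\subset\dots\subset\cJ^k$ of invariant subspaces. We argue by descending induction on the largest $j$ such that $V$ is a union of cosets of $H_j$. If $H_j=\cJ^k$, then $V=Y_1\times\cJ^k$ and $[\overline V]=[Y_1]\times1$ is universal.

Otherwise, let $V_1$ be the closure of $V+H_{j+1}$, which has codimension $r-1$. Modulo $H_j$ we have $V_1\cong V_2\times\C$ for a variety $V_2$, and $V$ is a prime divisor dominating $V_2$. The group acts on the last coordinate by affine maps with constant linear part. Hence the monic minimal polynomial $\phi$ of $V$ over $\C(V_2)$ is an eigenfunction. The cycle $\dv\phi-V$ consists of invariant subvarieties which are unions of cosets of $H_{j+1}$. Step 1 and the descending induction now show that $[\overline V]$ is universal.

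\medskip
To finish, take $Y$ to be a point and $k=1$. The subspace of jets with contact orders at least $\vm$ is reached from $\cJ$ by setting one Taylor coefficient at a time equal to zero. Each of these coefficients is an eigenfunction on the previous subspace, with $\chi=\lambda_s+j\psi$. By \eqref{eq:div}, each step multiplies the class by $\chi$ and subtracts terms with at least two leaves. This gives the formula for $\theta_1$. \qed

\medskip
Fix such an expression for $\Theta$, with each $\theta_k$ homogeneous. We define
\begin{equation}\label{eq:kappa}
\kappa^\vm(b_1,\dots,b_k):=\int_{\Mb_{0,k+1}}\Big(\text{coefficient of }\psi_1^{b_1-2}\cdots\psi_k^{b_k-2}\text{ in }\theta_k|_{\lambda=0}\Big).
\end{equation}

\section{Curve counts and embedding obstructions}\label{sec:counts}

In this section we prove Theorem~\ref{thm:A}. After recalling what we need about virtual classes, we map the space of stable maps to $\cE_d$ and pull back the class $\Theta_d$.

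\subsection{Virtual classes}

Let $M$ be a closed symplectic manifold, $J$ a tame almost complex structure, and $x_0\in M$. Let $\cX_A$ be the compact space of one-pointed genus zero stable maps in class $A\ne0$ which send the marked point to $x_0$. Choose an integral symplectic form $\Omega$ taming $J$. Weighting each component by its $\Omega$-area gives a map $\cX_A\to\fM_d$ with $d=\Omega(A)$. It is induced by an equivariant map from a compact $\mathrm{PU}(d+1)$-space with quotient $\cX_A$ to the variety presenting $\fM_d$.

Intersecting the virtual fundamental class with the point constraint gives a linear functional $\int_{\cX_A}$ on $\check H^{2c_1(A)-4}(\cX_A;\Q)$. We use the following standard properties. For the construction by global Kuranishi charts, see \cite{AMS,HS,Hir}.

\begin{enumerate}[label=(V\arabic*)]
\item The number $G_{M,A}=\int_{\cX_A}\psi^{c_1(A)-2}$ is independent of $J$ and $x_0$ and is deformation invariant. For a symplectic torus $T^{2N}$ we have $G_{M\times T^{2N},A\times[\mathrm{pt}]}=G_{M,A}$, and the invariants of $M\times T^{2N}$ in all other classes vanish.
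\item For $\gamma\in H^*(\Mb_{0,k+1})$ and $e_i\ge0$ we have
\[
\int_{\cX_A}\sum_{\vec d}\iota_*\Big(\gamma\prod_i\psi_i^{e_i}\Big)=\int_{\Mb_{0,k+1}}\gamma\ \cdot\!\!\sum_{B_1+\dots+B_k=A}\ \prod_i\int_{\cX_{B_i}}\psi^{e_i}.
\]
\item On the open set of regular maps with smooth domain and no automorphisms, the virtual class is the usual fundamental class.
\end{enumerate}

Property (V2) is the splitting axiom for virtual classes, applied at the $k$ nodes of a constant subcurve. The point constraint passes through this subcurve to each of the $k$ pieces.

\subsection{Proof of Theorem~\ref{thm:A}}

In the next lemma we allow $\dim M\ge2n$. We assume that $J$ is integrable near $x_0$ and that $z=(z_1,\dots,z_n)$ is part of a holomorphic coordinate system there. Admissibility refers to these $n$ functions.

\begin{lemma}\label{lem:section}
The map $\cX_A\to\fM_d$ has a continuous lift $\sigma:\cX_A\to\cE_d$ such that $\sigma(u)$ and $z\circ u$ have the same $K$-jet at the base point of every leaf. If $\sigma(u)\in\cZ_d$, then $u$ is $\vm$-admissible.
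\end{lemma}

\begin{proof}
The requirement is that $f\equiv Q\cdot(z\circ u)$ to order $K$ at each base point. This is preserved by convex combinations of pairs $(Q,f)$. Using a partition of unity and averaging over $\mathrm{PU}(d+1)$, it suffices to construct $\sigma$ locally.

Near a given map $u_0$, choose $y_i$ and $\eps$ as in \S\ref{ss:local}, so that all nearby maps send $C^\circ$ into the coordinate chart. Define $g_i$ from $h=z\circ u$. These depend continuously on $u$. The bundle $\cL(-K\sum p_i)$ has nonnegative degree on each component, so it has a continuous family of sections $Q$ with $Q(o)=1$. Then $f=Q\sum_ig_i(y_i)$ is a tuple of sections of $\cL$, and it has the required jets by Lemma~\ref{lem:trunc}.

The contact orders of $u$ and $\sigma(u)$ agree unless both exceed $K\ge\max_s m_s$. So the last statement follows from Lemma~\ref{lem:hidden}.
\end{proof}

Assume now that $c_1(A)=|\vm|-n+2$, and put $\lambda=0$. By Proposition~\ref{prop:cusp}, (V2) and \eqref{eq:kappa},
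\begin{equation}\label{eq:NTheta}
\int_{\cX_A}\sigma^*\Theta_d=\bN^\vm_{M,A}.
\end{equation}
The class $\sigma^*\Theta_d$ is supported on $\sigma^{-1}(\cZ_d)$. Hence, {\em if $\bN^\vm_{M,A}\ne0$, there is an $\vm$-admissible map in class $A$ for every $J$ as above.}

\begin{proof}[Proof of Theorem~\ref{thm:A}(a)]
Under the hypothesis, $\sigma^{-1}(\cZ_d)$ is exactly the set of constrained spheres. It is closed in $\cX_A$ and discrete by regularity, hence finite. Near each of its points $\cX_A$ is a manifold, and $\cZ_d$ is cut out by the Taylor coefficients which define the constraint. By (V3), each point contributes its usual sign to \eqref{eq:NTheta}.

Now suppose that $M$ is semipositive, that $\va$ is rationally independent and satisfies \eqref{eq:star}, and that $\vm=\Gamma_{c_1(A)-2}+\one$. This is the setting of \cite[Thm.~A]{MS1}. For a suitable $\va$ it also covers \cite[Thm.~B]{MS1}, by \cite[\S2.3]{MS1}.

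For generic $J$, every sphere has $c_1\ge0$, and simple spheres with contact conditions are regular. So a simple sphere through $x_0$ with Chern number $b$ and contact orders $\vm'$ has $|\vm'|\le b+n-2$. By \eqref{eq:Gamma}, this gives $b\ge2$ and $\min_sa_sm'_s\le\MM_{b-1}$.

Let $u$ be admissible. List the simple spheres underlying its roots, each repeated according to the degree of the cover, and let $b_1,\dots,b_k$ be their Chern numbers. Then
\[
\sum b_i\le c_1(A)\qquad\text{and}\qquad\sum\MM_{b_i-1}\ge\MM_{c_1(A)-1}.
\]
By \eqref{eq:star} we must have $k=1$, and then $b_1=c_1(A)$. So the unique root is a simple rigid constrained sphere, and any other nonconstant component has $c_1=0$. For generic $J$, the spheres with $c_1=0$ sweep out a set of real codimension at least four, and they miss the rigid constrained spheres. Thus $u$ is a simple regular sphere.
\end{proof}

For part (b) we use a standard area estimate.

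\begin{lemma}\label{lem:area}
Let $E(\vec b)\subset M$ be a symplectically embedded ellipsoid, and let $J$ be tame and standard on a neighborhood of it. A nonconstant $J$-holomorphic sphere $u$ with contact orders $\vm'$ at the center has area at least $\min_sb_sm'_s$.
\end{lemma}

\begin{proof}
Consider the plurisubharmonic function
\[
\varphi(z)=\sup\Big\{\sum_sr_s\Big(1+\log\frac{\pi|z_s|^2}{r_s}\Big)\ \Big|\ r_s\ge0,\ \sum_s\frac{r_s}{b_s}\ge1\Big\},
\]
where terms with $r_s=0$ are zero. Without the last constraint, the supremum would be attained at $r_s=\pi|z_s|^2$. Hence $\varphi=\pi|z|^2$ outside $E(\vec b)$. Inside, the supremum is attained on the simplex $\sum r_s/b_s=1$, so $\varphi=\max_sb_s\log|z_s|^2+O(1)$.

The current $\omega+\frac{\sqrt{-1}}{2\pi}\partial\bar\partial(\varphi-\pi|z|^2)$ is cohomologous to $\omega$. Its pullback by $u$ is a positive measure with an atom of mass $\min_sb_sm'_s$.
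\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}(b)]
After shrinking $\va$ slightly, we may assume that the embedding is defined on a neighborhood. Put $\tau=\min_sa_sm_s$. Restrict the embedding to the compact ellipsoid $E(\va,\tau,\dots,\tau)$. Its image lies in $M\times T^{2N}$ for a large torus.

Choose a tame $J$ on $M\times T^{2N}$ which is standard near this ellipsoid, and let $z_1,\dots,z_n$ be its first $n$ coordinates. By (V1), the right side of \eqref{eq:N} is the same for $M\times T^{2N}$ as for $M$. So there is an $\vm$-admissible map in class $A\times[\mathrm{pt}]$. By Lemma~\ref{lem:area}, its $i$th root has area at least $\min(\tau,\min_sa_sm^i_s)$. Summing over $i$ and using \eqref{eq:adm} gives $\omega(A)\ge\tau$.
\end{proof}

\section{The recursion}\label{sec:rec}

Theorem~\ref{thm:B} follows from a formal vanishing property of the polynomials \eqref{eq:N}. We state it and deduce the theorem in \S\ref{ss:vanish}, and prove it in \S\ref{ss:proofvanish}.

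\subsection{Proof of Theorem~\ref{thm:B} modulo a vanishing result}\label{ss:vanish}

Let $\Lambda$ be a commutative monoid with additive maps $c:\Lambda\to\Z$ and $\Omega:\Lambda\to\Z_{\ge0}$, where $\Omega$ has finite fibers and vanishes only at $0$. Suppose that for each $B$ with $c(B)\ge2$ we are given $t_B\in\Q$, and, when $t_B\ne0$, a vector $v_B\in\Z^n_{\ge0}$ with $|v_B|=c(B)-1$. Put $t_B=0$ for all other $B$, and define
\begin{equation}\label{eq:P}
P_A=\sum_{k\ge1}\frac1{k!}\sum_{B_1+\dots+B_k=A}\frac{t_{B_1}\cdots t_{B_k}}{(v_{B_1}+\dots+v_{B_k})!}.
\end{equation}
For $c(A)=|\vm|-n+2$, let $\cN^\vm_A(P)$ denote the right side of \eqref{eq:N} with $P$ in place of $G$ and $c$ in place of $c_1$. Given $\va$, write $\|v\|=\max_sa_sv_s$.

\begin{prop}\label{prop:vanish}
Suppose that $\sum_i\|v_{B_i}\|<\min_sa_sm_s$ for every decomposition $A=B_1+\dots+B_k$ with $k\ge1$ and all $t_{B_i}\ne0$. Then $\cN^\vm_A(P)=0$.
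\end{prop}

For a closed symplectic manifold we take $\Lambda$ to be generated by the classes with $G_B\ne0$, and $v_B=\Gamma_{c_1(B)-1}$, so that $\|v_B\|=\MM_{c_1(B)-1}$.

\begin{lemma}\label{lem:compare}
Suppose that $\sum_i\MM_{c_1(B_i)-1}<\MM_{c_1(A)-1}$ for every decomposition $A=B_1+\dots+B_k$ with $k\ge2$ and all $\wT_{B_i}\ne0$. Then $\bT^\va_{M,A}=\bN^\vm_{M,A}$ for $\vm=\Gamma_{c_1(A)-2}+\one$.
\end{lemma}

\begin{proof}
Put $t_A=0$, and $t_B=\wT_B$ for $B\ne A$. By \eqref{eq:rec}, we have $P_B=G_B$ for every proper summand $B$ of $A$, while $P_A=G_A-\wT_A/\Gamma_{c_1(A)-1}!$. Therefore
\[
\bN^\vm_{M,A}-\cN^\vm_A(P)=\Gamma_{c_1(A)-2}!\,(G_A-P_A)=\bT^\va_{M,A}.
\]
Finally, $\cN^\vm_A(P)=0$ by Proposition~\ref{prop:vanish} and \eqref{eq:Gamma}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
For (a), Lemma~\ref{lem:compare} applies by \eqref{eq:star}. So by Theorem~\ref{thm:A}(a), $\bT^\va_{M,A}$ is the signed count of constrained spheres. This equals the count of planes by the equivalence proved in \cite[\S3.4]{MS1}.

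For (c), assume first that \eqref{eq:U} holds and that $\min_sa_sm_s>\omega(A)$. Take $t=\wT$, so that $P=G$. Every decomposition with nonzero $t_{B_i}$ satisfies $\sum\|v_{B_i}\|\le\omega(A)$. So $\bN^\vm_{M,A}=0$ by Proposition~\ref{prop:vanish}.

Conversely, suppose that \eqref{eq:U} fails. By Gromov compactness there is a class $A$ of least area for which it fails. For any decomposition as in Lemma~\ref{lem:compare} we then have
\[
\sum_i\MM_{c_1(B_i)-1}\le\sum_i\omega(B_i)=\omega(A)<\MM_{c_1(A)-1}.
\]
Hence $\bN^\vm_{M,A}=\bT^\va_{M,A}\ne0$ for $\vm=\Gamma_{c_1(A)-2}+\one$, while $\min_sa_sm_s=\MM_{c_1(A)-1}>\omega(A)$. This proves (c).

Part (b) follows from (c) and Theorem~\ref{thm:A}(b).
\end{proof}

\subsection{Proof of the vanishing result}\label{ss:proofvanish}

We realize $P$ by a formal localization sum whose fixed loci avoid $\cZ_d$. Recognizing such a sum by its poles is a method of Givental \cite{Giv} and Brown \cite{Bro}. Put $\Bbbk=\Q(\lambda_1,\dots,\lambda_n)$. We need the following elementary fact; for a related statement see \cite[\S6.1]{KS}.

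\begin{lemma}\label{lem:log}
For $p\ge1$, let $R_p\in\Bbbk[k_1,\dots,k_r]$ satisfy $\deg R_p\le p+1$ and $R_p(0)=0$. Put
\[
F=\sum_{\mathbf k\in\Z^r_{\ge0}}\frac{\eta^{\mathbf k}}{\mathbf k!\,\hbar^{|\mathbf k|}}\exp\Big(\sum_{p\ge1}\hbar^pR_p(\mathbf k)\Big).
\]
Then $\hbar\log F$ contains no negative powers of $\hbar$.
\end{lemma}

\begin{proof}
Replace $R_p$ by $\eps R_p$ and write $F=e^{S/\hbar}$. Then $S=\sum\eta_i$ at $\eps=0$, and
\[
\partial_\eps S=\sum_p\hbar^{p+1}e^{-S/\hbar}R_p(\eta_1\partial_{\eta_1},\dots,\eta_r\partial_{\eta_r})\,e^{S/\hbar}.
\]
Since $\deg R_p\le p+1$, each term on the right is a polynomial in $\hbar$, $\eta$ and the derivatives of $S$. By induction on the order in $\eps$, the series $S$ has no negative powers of $\hbar$. Each coefficient of $S$ in $\eta$ and $\hbar$ is a polynomial in $\eps$, so we may put $\eps=1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:vanish}]
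\emph{Step 1: formal localization sums.} A {\bf leaf type} is a triple $x=(B,s,j)$ with $0\ne B\in\Lambda$, $1\le s\le n$ and $j\ge1$. Put $\epsilon(x)=-\lambda_s/j$.

Given leaf types $x_1,\dots,x_k$, attach smooth leaves of weights $\Omega(B_i)$ to the universal curve over $\Mb_{0,k+1}$. Let a finite cover of $T$ rotate the $i$th leaf so that $\psi_i=\epsilon_i:=\epsilon(x_i)$. Denote this equivariant family by $F_{\vec x}$. Let $\psi'_i$ be the cotangent class of $\Mb_{0,k+1}$ at the $i$th attaching point.

Suppose that we are given numbers $\varpi(x)\in\Bbbk$, only finitely many of them nonzero for each $B$. For $\beta\in H^*(\fM_{\Omega(A)})[\lambda]$ put
\[
I_A(\beta)=\sum_{k\ge1}\frac1{k!}\sum_{\substack{x_1,\dots,x_k\\ \sum B_i=A}}\ \prod_i\varpi(x_i)\int_{\Mb_{0,k+1}}\frac{F_{\vec x}^*\beta}{\prod_i(-\epsilon_i-\psi'_i)},
\]
where the denominator is omitted when $k=1$.

The functionals $I_A$ satisfy the identity in (V2). To see this, intersect a family with $l$ leaves with a gluing map having $k\geq 2$ factors. The components of the intersection are indexed by ordered partitions of the $l$ leaves into $k$ nonempty groups. A group with several leaves corresponds to a transverse boundary divisor of $\Mb_{0,l+1}$. A group consisting of the single leaf $i$ contributes the excess normal bundle $-\epsilon_i-\psi'_i$, which cancels its denominator. The integral over each component therefore factors. Summing over partitions turns $1/l!$ into the product of the reciprocal factorials of the group sizes, as required.

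We use the standard formula
\[
\int_{\Mb_{0,k+1}}\prod_{i=0}^k\frac1{w_i-\psi'_i}=\frac{(\sum_i w_i^{-1})^{k-2}}{\prod_i w_i}.
\]
It shows that the series $F^\varpi=1+\sum_Aq^AI_A\big(1/\hbar(\hbar-\psi)\big)$ is given by
\begin{equation}\label{eq:Fvarpi}
F^\varpi=\sum_{k\ge0}\frac1{k!\,\hbar^k}\sum_{x_1,\dots,x_k}\ \prod_i\frac{\varpi(x_i)q^{B_i}}{-\epsilon_i}\cdot\Big(1-\hbar\sum_i\epsilon_i^{-1}\Big)^{k-2}.
\end{equation}
The terms with $k=1$ are $\varpi(x)q^B/\hbar(\hbar-\epsilon(x))$. The terms with $k\ge2$ are polynomials in $\hbar^{-1}$ divisible by $\hbar^{-2}$.

\medskip\noindent\emph{Step 2: matching with $P$.} Consider the equivariant version of \eqref{eq:P},
\[
F=\sum_{k\ge0}\frac1{k!\,\hbar^k}\sum_{B_1,\dots,B_k}\ \prod_it_{B_i}q^{B_i}\ \prod_{s=1}^n\ \prod_{j=1}^{\sum_iv_{B_i,s}}\frac1{\lambda_s+j\hbar}.
\]
For $B\ne0$, the coefficient $F_B$ of $q^B$ is a rational function of $\hbar$ which is $O(\hbar^{-2})$ at infinity. Away from $0$ it has only simple poles, at points $-\lambda_s/j$. For $x=(B,s,j)$ define
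\[
\varpi(x)=\epsilon(x)\operatorname{Res}_{\hbar=\epsilon(x)}F_B.
\]
We claim that $F^\varpi=F$.

Expanded at $\hbar=0$, both series have the form in Lemma~\ref{lem:log}, and only finitely many variables matter in each degree. For \eqref{eq:Fvarpi} this is clear from the Taylor series of the logarithm. For $F$ it holds because $\sum_{j\le v}j^p$ is a polynomial in $v$ of degree $p+1$ with no constant term.

Suppose that the coefficients of the two series agree for all classes with $\Omega$ less than $\Omega(B)$. By the choice of $\varpi$, the difference $F_B-F^\varpi_B$ is a polynomial in $\hbar^{-1}$ divisible by $\hbar^{-2}$. It is also the coefficient of $q^B$ in $\log F-\log F^\varpi$, so by Lemma~\ref{lem:log} it has at most a simple pole at $0$. Hence it is zero, which proves the claim.

Thus $I_B(\psi^e)$ is the coefficient of $\hbar^{-e-2}$ in the expansion of $F_B$ at infinity. This is a polynomial in $\lambda$. At $\lambda=0$ it equals $P_B$ if $e=c(B)-2$, and zero otherwise. By Proposition~\ref{prop:cusp} and Step 1, $I_A(\Theta)$ is therefore a polynomial in $\lambda$, and
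\[
I_A(\Theta)|_{\lambda=0}=\cN^\vm_A(P).
\]

\medskip\noindent\emph{Step 3: the fixed loci avoid $\cZ_d$.} If $\varpi(B,s,j)\ne0$, then $B$ has a decomposition $\sum B'_l$ with all $t_{B'_l}\ne0$ and $j\le\sum_lv_{B'_l,s}$. In particular $a_sj\le\sum_l\|v_{B'_l}\|$. By the hypothesis, every family $F_{\vec x}$ contributing to $I_A$ then satisfies
\begin{equation}\label{eq:small}
\sum_ia_{s_i}j_i<\min_sa_sm_s.
\end{equation}
This implies $j_i<m_{s_i}\le K$.

We can therefore lift $F_{\vec x}$ equivariantly to $\cE_{\Omega(A)}$. On the $i$th leaf, with affine coordinate $y$, we let $Q$ vanish only at $y=\infty$ and let $h$ be $y^{j_i}$ times the $s_i$th basis vector of $\C^n$. By \eqref{eq:small} and Lemma~\ref{lem:hidden}, the lift is disjoint from $\cZ_{\Omega(A)}$. So $F_{\vec x}^*\Theta=0$ for every contributing family, and $I_A(\Theta)=0$.
\end{proof}

\section{Ellipsoids in balls}\label{sec:ball}

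In this section we prove Theorem~\ref{thm:C}. We collect the four-dimensional input in \S\ref{ss:stairs}, give the proof modulo a lemma on Laurent polynomials in \S\ref{ss:proofC}, and prove that lemma in \S\ref{ss:vol}. By scaling we assume that $\mu=1$.

\subsection{Two staircases}\label{ss:stairs}

We treat the two sequences together. Let $(S,\nu,e)$ be either $(\CP^2,3,1)$ or $(\CP^1\times\CP^1,2,2)$, and write $b_j$ for $\beta_j$ or $\beta'_j$ respectively. Then
\[
b_0=\nu-1,\qquad b_1=\nu-\tfrac12,\qquad b_{j+1}=\nu-\frac1{eb_j}.
\]
The sequence increases to the larger root $b_\infty$ of $eb(\nu-b)=1$. Write $b_j=q_j/d_j$ in lowest terms and put $p_j=\nu d_j-q_j$. The triples $(p_j,q_j,d_j)$ begin
\[
(1,2,1),\ (1,5,2),\ (2,13,5),\ \dots\qquad\text{and}\qquad(1,1,1),\ (1,3,2),\ (1,5,3),\ (3,17,10),\ \dots.
\]
In the first case $(q_{j+1},d_{j+1})=(3q_j-d_j,\,q_j)$. In the second case $(q_{j+1},d_{j+1})$ is $(4q_j-d_j,\,2q_j)$ for $j$ even, and half of this vector for $j$ odd. It follows by induction that
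\begin{equation}\label{eq:farey}
b_{j+1}-b_j=\frac1{d_jd_{j+1}},\qquad\gcd(p_j,q_j)=1,\qquad d_j\ge2\ \text{ for }j\ge1.
\end{equation}
For $j\ge1$, the fractions $q_j/p_j$ are outer corners of the Fibonacci staircase \cite{McSch} and the Pell staircase \cite{FM} respectively.

Write $E\rightsquigarrow E'$ if $\lambda E\hooks E'$ for all $\lambda<1$. We use the following published results.

\begin{enumerate}[label=(K\arabic*)]
\item $E(\beta_j,1/\beta_j)\rightsquigarrow B^4(1)$ by \cite{McSch}, and $E(2\beta'_j,1/\beta'_j)\rightsquigarrow E(1,2)$ by \cite{FM}.
\item If $E(\va)\rightsquigarrow E(\va')$, then $E(\va,\vec c\,)\rightsquigarrow E(\va',\vec c\,)$ for every $\vec c$ \cite[Prop.~2.1]{BH}.
\item For $j\ge1$, the surface $S$ contains a rational algebraic curve with a $(p_j,q_j)$ cusp and Chern number $p_j+q_j$ \cite[Thm.~B]{MS2}. For $\CP^2$ these are the curves of Orevkov \cite{Ore}.
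\item In dimension four, for coprime $p,q$, the count of spheres with contact orders $(p,q)$ is nonnegative in every class with $c_1=p+q$. It is positive in the class of a curve as in (K3) \cite[Thm.~E, Cor.~F]{MS1}.
\item $G_{\CP^n,d}=(d!)^{-(n+1)}$ and $G_{\CP^1\times\CP^1,(i,j)}=(i!\,j!)^{-2}$ \cite{Giv}.
\end{enumerate}

Let $\CT$ denote the constant term, and put $W_0=w_1+\dots+w_n+(w_1\cdots w_n)^{-1}$.

\begin{lemma}\label{lem:vol}
Let $W$ be a Laurent polynomial in $w_1,\dots,w_n$ with $\CT(W^k)=\CT(W_0^k)$ for all $k\ge0$. Then the polyhedron
\[
\Delta=\{r\in\R^n\mid\langle u,r\rangle\le1\text{ for every exponent $u$ of }W\}
\]
has volume at most $(n+1)^n/n!$.
\end{lemma}

\subsection{Proof of Theorem~\ref{thm:C} modulo the lemma}\label{ss:proofC}

The implication (a)$\Rightarrow$(b) is clear. The implication (b)$\Rightarrow$(c) is Theorem~\ref{thm:B}(b), since the superpotential is unchanged when $\va$ is rescaled. For (d)$\Rightarrow$(a), the first family is covered by (K1) and (K2). For the second family, the same results give
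\[
E\big(2\beta'_j,\tfrac1{\beta'_j},\tfrac12,1,\dots,1\big)\rightsquigarrow E\big(1,2,\tfrac12,1,\dots,1\big)\rightsquigarrow B^{2n}(1).
\]
It remains to prove (c)$\Rightarrow$(d). Put $\vartheta_s=1/a_s$, so that $\sum\vartheta_s<n+1$. Write $\wT_d$ for the number in \eqref{eq:rec} in degree $d$, and $\lfloor d\vartheta\rfloor$ for the vector with entries $\lfloor d\vartheta_s\rfloor$.

\medskip\noindent\emph{Step 1: a product inequality.} The inequality $\MM_{(n+1)d-1}\le d$ says that $|\lfloor d\vartheta\rfloor|\ge(n+1)d-1$. On the other hand, $|\lfloor d\vartheta\rfloor|<(n+1)d$. So (c) gives
\begin{equation}\label{eq:tight}
\wT_d\ne0\quad\Longrightarrow\quad\Gamma_{(n+1)d-1}=\lfloor d\vartheta\rfloor.
\end{equation}
In particular, $\wT_d\ne0$ forces $d\,(n+1-\sum\vartheta_s)\le1$. Hence
\[
W=w_1+\dots+w_n+\sum_d\wT_d\,w^{-\lfloor d\vartheta\rfloor}
\]
is a Laurent polynomial. Expanding its powers and using \eqref{eq:rec} and (K5), we find that $\CT(W^k)/k!$ is $(d!)^{-(n+1)}$ if $k=(n+1)d$, and zero otherwise. The same is true for $W_0$.

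Let $\rho\in\R^n_{\ge0}$ satisfy $\langle\vartheta,\rho\rangle\le n+1$. If $\wT_d\ne0$, then
\[
\langle-\lfloor d\vartheta\rfloor,\one-\rho\rangle\le-\big((n+1)d-1\big)+(n+1)d=1.
\]
So $\one-\rho\in\Delta$. These points form a simplex of volume $(n+1)^n/(n!\prod\vartheta_s)$, and Lemma~\ref{lem:vol} gives
\begin{equation}\label{eq:prod}
\vartheta_1\cdots\vartheta_n\ge1.
\end{equation}

\medskip\noindent\emph{Step 2: integer parts.} Write $\vartheta=\vec k+\xi$ with $\vec k=\lfloor\vartheta\rfloor$. Since $\wT_1\ne0$, we have $|\vec k|=n$ by \eqref{eq:tight}, and so $\sum\xi_s<1$. Let $\zeta$ be the number of indices with $k_s=0$. Then $\zeta=\sum_{k_s\ge1}(k_s-1)$, and hence $\prod_{k_s\ge1}k_s\le2^\zeta$.

If $\zeta=0$, then $\vartheta\ge\one$ and $E(\va)\subset B^{2n}(1)$.

Suppose that $\zeta\ge2$, and let $\varsigma<1$ be the sum of the $\xi_s$ with $k_s=0$. The inequality of arithmetic and geometric means gives
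\[
\prod_s\vartheta_s\le(\varsigma/\zeta)^\zeta\cdot2^\zeta\exp(1-\varsigma)\le\varsigma\exp(1-\varsigma)<1.
\]
This contradicts \eqref{eq:prod}.

So we may assume that $\zeta=1$ and $\vec k=(0,2,1,\dots,1)$. Then $\wT_1=2$, and \eqref{eq:rec} gives
\[
\frac{\wT_2}{\Gamma_{2n+1}!}=\frac1{2^{n+1}}-\frac1{12\cdot2^{n-2}}\ne0.
\]
By \eqref{eq:tight}, some $\xi_s$ is at least $\frac12$. If $\xi_1\ge\frac12$, then $\vartheta\ge(\frac12,2,1,\dots,1)$, which is (d) for $\beta_0$. After a permutation, two cases remain:
\begin{itemize}
\item $\xi_2\ge\frac12$, in which case we take $S=\CP^2$ and $(\alpha,b)=(\vartheta_1,\vartheta_2)$;
\item $\xi_3\ge\frac12$, in which case we take $S=\CP^1\times\CP^1$ and $(\alpha,b)=(\vartheta_1,\vartheta_3)$.
\end{itemize}
Call the other $n-2$ indices {\bf passive}, and put $\delta=\nu-\alpha-b$. In both cases $b\ge b_1$ and $0<\delta<\frac12$. The passive $\xi_s$ have sum less than $\delta$, and the passive $k_s$ have product $e$.

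\medskip\noindent\emph{Step 3: locating the step.} By \eqref{eq:prod} we have $1<e\alpha b\exp(\delta)\le e\alpha b/(1-\delta)$. Substituting $\alpha=\nu-b-\delta$ gives
\begin{equation}\label{eq:delta}
\delta<\frac{eb(\nu-b)-1}{eb-1}.
\end{equation}
Since $\delta>0$, this forces $b<b_\infty$. So $b_j\le b<b_{j+1}$ for some $j\ge1$.

The right side of \eqref{eq:delta} is decreasing on $[b_1,b_\infty]$. We also have $eb_j(\nu-b_j)-1=eb_j(b_{j+1}-b_j)$ and $eb_j\ge\frac52$. Together with \eqref{eq:farey}, this gives
\begin{equation}\label{eq:delta2}
\delta<\frac{eb_j}{eb_j-1}\cdot\frac1{d_jd_{j+1}}\le\frac5{3d_jd_{j+1}}<\frac1{d_{j+1}}.
\end{equation}
If $\alpha\ge1/(eb_j)$, then (d) holds with the index $j$. It remains to exclude the case $\alpha<1/(eb_j)=\nu-b_{j+1}$. Writing $(p,q,d)=(p_{j+1},q_{j+1},d_{j+1})$, in this case we have
\begin{equation}\label{eq:notch}
\alpha<p/d,\qquad b<q/d.
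\end{equation}

\medskip\noindent\emph{Step 4: reduction to the surface.} By \eqref{eq:delta2}, $\lfloor l\vartheta_s\rfloor=lk_s$ for every passive $s$ and every $l\le d$. For $l\le d$ put
\[
t_l=\wT_l,\qquad v_l=(\lfloor l\alpha\rfloor,\lfloor lb\rfloor),
\]
and put $t_l=0$ for $l>d$. If $t_l\ne0$, then $|v_l|=\nu l-1$ by \eqref{eq:tight}. So these are data as in \S\ref{ss:vanish}, in two variables, with $\Lambda=\Z_{\ge0}$ and $c(l)=\nu l$.

Multiply \eqref{eq:rec} in degree $l\le d$ by the product of $(lk_s)!$ over the passive indices. This cancels the passive factorials in every denominator, and gives
\[
P_l=\frac1{(l!)^3}\quad\text{if }S=\CP^2,\qquad\quad P_l=\frac{(2l)!}{(l!)^4}=\sum_{i+i'=l}\frac1{(i!\,i'!)^2}\quad\text{if }S=\CP^1\times\CP^1.
\]
By (K5), $P_l$ is the sum of $G_{S,B}$ over all classes with $c_1(B)=\nu l$. The coefficients in \eqref{eq:N} depend only on Chern numbers, so
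\[
\cN^{(p,q)}_d(P)=\sum_{c_1(A)=p+q}\bN^{(p,q)}_{S,A}.
\]
The right side is positive, by Theorem~\ref{thm:A}(a), (K3) and (K4).

Now apply Proposition~\ref{prop:vanish} with the shape $(1/\alpha,1/b)$. We have $\|v_l\|\le l$ for all $l$, while $\min(p/\alpha,q/b)>d$ by \eqref{eq:notch}. So the left side is zero. This contradiction completes the proof. \qed

\subsection{Proof of Lemma~\ref{lem:vol}}\label{ss:vol}

We continue the common period around the positive critical value of $W_0$, and compute the growth of its variation in two ways. The link between such growth rates and volumes of polytopes is familiar from tropical approaches to periods; see \cite{AGIS}.

Put $\mathbb G=(\C^*)^n$ and $\Upsilon=d\log w_1\wedge\dots\wedge d\log w_n$, and let $\mathbb T\subset\mathbb G$ be the unit torus. For large $t$ put
\[
\Pi(t)=\sum_{k\ge0}\CT(W^k)\,t^{-k-1}=\frac1{(2\pi\sqrt{-1})^n}\int_{\mathbb T}\frac{\Upsilon}{t-W}.
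\]
By hypothesis, the same formula holds with $W_0$ in place of $W$.

\medskip\noindent\emph{Step 1: the variation.} On $\mathbb T$ we have $|W_0|\le n+1$, and $W_0=n+1$ only at $w=\one$. This is a nondegenerate critical point, and it is the minimum of $W_0$ on $\R^n_{>0}$. For $t>n+1$, the vanishing cell $\{w\in\R^n_{>0}\mid W_0\le t\}$ meets $\mathbb T$ transversely in one point.

Continue $\Pi$ from large real $t$ along a path close to the real axis, once around $t=n+1$, and back. By the Picard--Lefschetz formula \cite{Pham}, $\Pi$ changes by
\[
\pm(2\pi\sqrt{-1})^{1-n}\,V_0'(t),\qquad V_0(t):=\vol\{r\in\R^n\mid W_0(\exp r)\le t\}.
\]

We now compute the same variation using $W$. The map $W:\mathbb G\to\C$ is a locally trivial fibration outside a finite set of values \cite{Ver}, and we take the loop to avoid this set. Transporting $\mathbb T$ along the loop gives a cycle in $\mathbb G\setminus W^{-1}(t)$ which is homologous to $\mathbb T$ in $\mathbb G$. By Leray's exact sequence, the difference of the two cycles is the tube over an integral class $\sigma_t\in H_{n-1}(W^{-1}(t);\Z)$. The residue formula then gives
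\begin{equation}\label{eq:var}
\int_{\sigma_t}\frac{\Upsilon}{dW}=\pm V_0'(t)\qquad\text{for all large real }t.
\end{equation}

\medskip\noindent\emph{Step 2: a semialgebraic chain.} For large $t_1$, the map $W$ is semialgebraically trivial over $[t_1,\infty)$, by Hardt's theorem \cite[\S9.3]{BCR}. We may therefore represent the classes $\sigma_t$ by a semialgebraic family of compact cycles. For $t_1\le t\le R$ they sweep out an $n$-chain $\Sigma_R$. Integrating \eqref{eq:var} gives
\begin{equation}\label{eq:growth}
\pm\int_{\Sigma_R}\Upsilon=V_0(R)+O(1)=\frac{(n+1)^n}{n!}(\log R)^n+O\big((\log R)^{n-1}\big).
\end{equation}

Put $\Log w=(\log|w_1|,\dots,\log|w_n|)$. Semialgebraic functions grow at most polynomially, so $|\Log w|\le C\log R$ on $\Sigma_R$ for some constant $C$.

Expand $\Upsilon$ using $d\log w_s=d\log|w_s|+\sqrt{-1}\,d\arg w_s$. Each term is pulled back by a semialgebraic map which records $|w_s|$ for some indices and $w_s/|w_s|$ for the others. The finite fibers of these maps on $\bigcup_R\Sigma_R$ have bounded cardinality. By the area formula, every term containing an angular factor contributes $O((\log R)^{n-1})$. Hence
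\begin{equation}\label{eq:deg}
\int_{\Sigma_R}\Upsilon=\int_{\R^n}\deg(\Log|_{\Sigma_R},r)\,dr+O\big((\log R)^{n-1}\big).
\end{equation}
The degree here is uniformly bounded almost everywhere, and it vanishes for $|r|>C\log R$. Up to sign, it is the winding number of $\Log\sigma_R$ about $r$ minus that of $\Log\sigma_{t_1}$. The second winding number contributes $O(1)$.

\medskip\noindent\emph{Step 3: the winding number.} Consider the functions $\langle u,r\rangle$, where $u$ is a nonzero exponent of $W$, together with the constant function $\log R$. There is a constant $C'$ with the following property for large $R$. If one of these functions exceeds all the others by $C'$ at $r$, then $W-R$ has no zero in $\Log^{-1}(r)$, because one monomial dominates.

This defines finitely many convex regions disjoint from $\Log\sigma_R$. Their complement lies within bounded distance of finitely many hyperplanes, so it contributes $O((\log R)^{n-1})$ to \eqref{eq:deg}. The winding number of $\Log\sigma_R$ is constant on each region, and is zero on the unbounded ones.

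The region belonging to an exponent $u\ne0$ is preserved by dilations with factor at least $1$, so it is empty or unbounded. The region belonging to $\log R$ is $(\log R-C')\Delta$. Its winding number is an integer $\ell$ which is independent of $R$, and $\ell=0$ if $\Delta$ is unbounded.

Comparing \eqref{eq:growth} with \eqref{eq:deg}, we find that $\ell\ne0$, that $\Delta$ is bounded, and that
\[
|\ell|\cdot\vol\Delta=\frac{(n+1)^n}{n!}.
\]
Since $|\ell|\ge1$, the lemma follows. \qed

\begin{thebibliography}{FMSS}

\bibitem[AGIS]{AGIS} M. Abouzaid, S. Ganatra, H. Iritani and N. Sheridan, \emph{The Gamma and Strominger--Yau--Zaslow conjectures: a tropical approach to periods}, Geom. Topol. \textbf{24} (2020).

\bibitem[AMS]{AMS} M. Abouzaid, M. McLean and I. Smith, \emph{Complex cobordism, Hamiltonian loops and global Kuranishi charts}, arXiv:2110.14320.

\bibitem[BCR]{BCR} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real algebraic geometry}, Springer, 1998.

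\bibitem[Bro]{Bro} J. Brown, \emph{Gromov--Witten invariants of toric fibrations}, Int. Math. Res. Not. (2014).

\bibitem[BH]{BH} O. Buse and R. Hind, \emph{Symplectic embeddings of ellipsoids in dimension greater than four}, Geom. Topol. \textbf{15} (2011).

\bibitem[CGH]{CGH} D. Cristofaro-Gardiner and R. Hind, \emph{Symplectic embeddings of products}, Comment. Math. Helv. \textbf{93} (2018).

\bibitem[Fai]{Fai} S. Faisal, \emph{Stabilized symplectic embeddings of higher-dimensional ellipsoids}, arXiv:2512.08720.

\bibitem[FM]{FM} D. Frenkel and D. M\"uller, \emph{Symplectic embeddings of 4-dimensional ellipsoids into cubes}, J. Symplectic Geom. \textbf{13} (2015).

\bibitem[FMSS]{FMSS} W. Fulton, R. MacPherson, F. Sottile and B. Sturmfels, \emph{Intersection theory on spherical varieties}, J. Algebraic Geom. \textbf{4} (1995).

\bibitem[Gat]{Gat} A. Gathmann, \emph{Absolute and relative Gromov--Witten invariants of very ample hypersurfaces}, Duke Math. J. \textbf{115} (2002).

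\bibitem[Giv]{Giv} A. Givental, \emph{Equivariant Gromov--Witten invariants}, Int. Math. Res. Not. (1996); and \emph{A mirror theorem for toric complete intersections}, Progr. Math. \textbf{160} (1998).

\bibitem[Hir]{Hir} A. Hirschi, \emph{Properties of Gromov--Witten invariants defined via global Kuranishi charts}, arXiv:2312.03625.

\bibitem[HS]{HS} A. Hirschi and M. Swaminathan, \emph{Global Kuranishi charts and a product formula in symplectic Gromov--Witten theory}, arXiv:2212.11797.

\bibitem[KS]{KS} M. Kontsevich and Y. Soibelman, \emph{Cohomological Hall algebra, exponential Hodge structures and motivic Donaldson--Thomas invariants}, Commun. Number Theory Phys. \textbf{5} (2011).

\bibitem[McSch]{McSch} D. McDuff and F. Schlenk, \emph{The embedding capacity of 4-dimensional symplectic ellipsoids}, Ann. of Math. \textbf{175} (2012).

\bibitem[MS1]{MS1} D. McDuff and K. Siegel, \emph{Ellipsoidal superpotentials and singular curve counts}, arXiv:2308.07542.

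\bibitem[MS2]{MS2} D. McDuff and K. Siegel, \emph{Singular algebraic curves and infinite symplectic staircases}, arXiv:2404.14702.

\bibitem[MS3]{MS3} D. McDuff and K. Siegel, \emph{Sesquicuspidal curves, scattering diagrams, and symplectic nonsqueezing}, arXiv:2412.00561.

\bibitem[MiS]{MiS} G. Mikhalkin and K. Siegel, \emph{Ellipsoidal superpotentials and stationary descendants}, arXiv:2307.13252.

\bibitem[Ore]{Ore} S. Yu. Orevkov, \emph{On rational cuspidal curves I}, Math. Ann. \textbf{324} (2002).

\bibitem[Pha]{Pham} F. Pham, \emph{Singularities of integrals}, Springer, 2011.

\bibitem[Sie]{Sie} K. Siegel, \emph{Lectures on stabilized ellipsoid embeddings}, arXiv:2511.12925.

\bibitem[Ver]{Ver} J.-L. Verdier, \emph{Stratifications de Whitney et th\'eor\`eme de Bertini--Sard}, Invent. Math. \textbf{36} (1976).

\end{thebibliography}

\end{document}
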